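\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Random iterations and wandering domains]{Random holomorphic iterations and wandering domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Sullivan's no wandering domains theorem for random iteration. It holds for every stationary sequence of rational maps, or of entire maps with finitely many singular values, that satisfies a logarithmic moment condition. Neither independence nor hyperbolicity is assumed. We deduce that a polynomial skew product of $\C^2$ has no wandering Fatou component over a Siegel disk. We also construct a stationary sequence of polynomials under which a Fatou component shrinks to diameter zero, so non-wandering cannot be improved to recurrence.
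\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be the sphere $\Chat$ or the plane $\C$, and let $f_1,f_2,f_3,\ldots$ be nonconstant holomorphic self maps of $X$, drawn at random. For $0\le k\le n$ put
$$F_{k,n}=f_n\circ\cdots\circ f_{k+1},$$
where $F_{k,k}$ is the identity. The \emph{Fatou set at time $k$}, denoted $\FF_k$, is the largest open subset of $X$ on which $\{F_{k,n}\}_{n\ge k}$ is a normal family. Since $f_{k+1}^{-1}(\FF_{k+1})=\FF_k$, a component $V$ of $\FF_k$ is mapped by $F_{k,n}$ into a component of $\FF_n$, which we call $V_n$. We say that a component $V$ of $\FF_j$ and a component $V'$ of $\FF_k$ \emph{merge} if $V_n=V'_n$ for some $n$, and hence for all larger $n$.

Two questions arise: how the compositions behave inside a chain of components, and which chains occur. The first leads to extensions of the Denjoy--Wolff theorem. Beardon, Carne, Minda and Ng \cite{BCMN} and Keen and Lakic \cite{KL} compared the Poincar\'e metric of the unit disk $\Delta$ with that of a subdomain. Together they showed that all backward compositions of maps from $\Delta$ into the subdomain have only constant limits exactly when the subdomain does not contain arbitrarily large hyperbolic disks. See \cite{AC,AS} for later developments. This paper is about the second question. For a single map it is answered by the following results.

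\vspace{.1in}
\noindent{\bf Sullivan's Theorem} (\cite{Su}). \ {\em Every Fatou component of a rational map of degree at least two is eventually periodic.}

\vspace{.1in}
\noindent{\bf Theorem ELGK} (Eremenko and Lyubich \cite{EL}, Goldberg and Keen \cite{GK}). \ {\em The same holds for a transcendental entire map with finitely many singular values.}
\vspace{.1in}

The original proofs use the fact that the map lies in a finite dimensional deformation space. A sequence of maps does not, and Comerford \cite{Co} showed that Sullivan's theorem fails for suitable bounded sequences of polynomials. The positive results we know of require noise that is spread over an open set of parameters \cite{FS}, some form of hyperbolicity \cite{Se,Sumi}, or maps that nearly commute \cite{HM}. We show that stationarity is enough.

Let $(\Theta,\PP)$ be a probability space and $\sigma:\Theta\to\Theta$ a measure preserving map, not necessarily invertible or ergodic. Let $\omega\mapsto f_\omega$ be a measurable family of maps, and set $f_n=f_{\sigma^{n-1}\omega}$. Every stationary sequence, and in particular every independent identically distributed sequence, has this form. We assume one of the following.
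\begin{itemize}
\item[(R)] $X=\Chat$, each $f_\omega$ is a nonconstant rational map with spherical Lipschitz constant $L_\omega\geq1$, and
$$\EE\big[(\deg f_\omega)(1+\log L_\omega)\big]<\infty .$$
In this case $S_\omega$ denotes the set of critical values of $f_\omega$.
\item[(E)] $X=\C$, each $f_\omega$ is a transcendental entire map whose set $S_\omega$ of singular values is finite and depends measurably on $\omega$, and
$$\EE\big[\#S_\omega+\log R_\omega\big]<\infty,\qquad R_\omega=1+\max_{s\in S_\omega}|s|.$$
\end{itemize}
These conditions allow any compact family of rational maps, the maps $z^2+c_n$ with $\EE\log^+|c_1|<\infty$, and the maps $\lambda_ne^z$ with no restriction on the law of $\lambda_1\ne0$.

\begin{definition}
A \emph{random component} $U$ assigns to each $\omega$ a set $U(\omega)$ that is either empty or a component of $\FF_0(\omega)$, in such a way that $\{(\omega,z):z\in U(\omega)\}$ is measurable and $\PP(U\neq\emptyset)>0$. The set $U^k=U(\sigma^k\omega)$ is then empty or a component of $\FF_k$. We call $U$ \emph{wandering} if, almost surely, no two nonempty terms of the sequence $U^0,U^1,U^2,\ldots$ merge.
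\end{definition}

When $\Theta$ is a point, this says that the sets $f^n(U)$ lie in pairwise distinct components, which is the usual definition. In section~\ref{sec:wandering} we prove

\begin{thm}\label{thm:main}
Under either {\rm(R)} or {\rm(E)}, no random component is wandering.
\end{thm}

The theorem can be restated in terms of a single typical sequence. For $\epsilon>0$, call a component \emph{$\epsilon$-large} if its spherical area is at least $\epsilon$. Let $N_n(\epsilon)$ be the number of distinct components $V_n$, where $V$ runs over the $\epsilon$-large components of $\FF_0,\FF_1,\ldots,\FF_n$. In section~\ref{sec:merging} we prove

\begin{thm}\label{thm:path}
Under either {\rm(R)} or {\rm(E)}, the following statements hold almost surely.
\begin{enumerate}
\item For every component $V$ of $\FF_0$ and every $0<\epsilon<\area V$, there are infinitely many $k$ such that $V$ merges with an $\epsilon$-large component of $\FF_k$.
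\item For every $\epsilon>0$ we have $N_n(\epsilon)/n\to0$.
\end{enumerate}
\end{thm}

For a single map, a wandering domain of area $\epsilon$ would give $N_n(\epsilon)>n$. Thus each of these two theorems contains Sullivan's Theorem and Theorem ELGK.

\begin{example}
Stationarity cannot be omitted. Take parameters $c_j\to-2$ for which $0$ is periodic under $z^2+c_j$, and start with a small disk about $0$. Apply $z^2+c_1$ for a multiple of its period, then $z^2+c_2$ for a multiple of its period, and so on. Make each block so long that it carries the disk into the basin of the superattracting cycle of the next map. The disk then has bounded orbit and lies in a bounded component $V$ of $\FF_0$. Since $f_n\to z^2-2$, the bounded components of $\FF_k$ lie in any given neighborhood of $[-2,2]$ when $k$ is large. So their areas tend to zero, and (1) fails for $V$.
\end{example}

In section~\ref{sec:siegel} we apply theorem~\ref{thm:main} to a deterministic problem in two variables. Consider a polynomial skew product $P(z,w)=(p(z),q(z,w))$. A Fatou component of $P$ with bounded orbit eventually lies over an attracting basin, a parabolic basin or a Siegel disk of $p$. Over a parabolic basin, wandering components exist, by the theorem of Astorg, Buff, Dujardin, Peters and Raissy \cite{ABDPR}. Over a superattracting basin they do not \cite{Li}, and Ji and Shen \cite{JS} excluded them over attracting basins in the unicritical case. The Siegel case was studied by Peters and Raissy \cite{PR}. They described all Fatou components near the invariant fiber, assuming that the rotation number is Brjuno and that the polynomial in that fiber has no critical point on its Julia set. We exclude wandering components with neither assumption, and over the whole Siegel disk.

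\begin{thm}\label{thm:siegel}
Let $P(z,w)=(\lambda z,p_z(w))$ act on $\Delta\times\C$, where $|\lambda|=1$ and $p_z$ is a polynomial of degree $d\ge2$ for every $z\in\Delta$, with coefficients holomorphic in $z$. Then every Fatou component of $P$ is eventually periodic.
\end{thm}

\begin{cor}\label{cor:siegel}
Let $P(z,w)=(p(z),q(z,w))$ be a polynomial map of $\C^2$, with $\deg p\ge2$ and $q$ monic of degree at least two in $w$. Then the projection of any wandering Fatou component with bounded orbit is eventually mapped into an attracting or parabolic basin of $p$.
\end{cor}

For a single map, a component that does not wander returns to a definite size infinitely often. In section~\ref{sec:shrinking} we show that this stronger property can fail for random iteration.

\begin{thm}\label{thm:shrink}
There is a stationary ergodic sequence of polynomials $f_n(z)=z^4-a_n$, with $1.2\le a_n\le2^{1/3}$, such that almost surely $0$ lies in a component $U$ of $\FF_0$ with $\diam U_n\to0$.
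\end{thm}

The proof of theorem~\ref{thm:main} compares Poincar\'e metrics of nested domains, as \cite{BCMN} and \cite{KL} do, but it compares areas instead of lengths. The map $F_{0,n}$ has only $O(n)$ singular values, and the complement of $O(n)$ points has hyperbolic area $O(n)$. A wandering random component would place a number of disjoint sets proportional to $n$ in such a complement, each of arbitrarily large area.

The idea of replacing quasiconformal deformations by the Gauss--Bonnet formula for punctured spheres is not ours. We recall it from recent work on wandering domains of a single map, due, to the best of our memory, to Z.~Ye and to N.~Prochorov, L.~Rempe and J.~Waterman. We cannot supply exact references, and everything we need is proved below. Our contribution is the form of the count for varying maps, its combination with stationarity, and the results in sections~\ref{sec:merging} to~\ref{sec:shrinking}. Lemma~\ref{lem:disk} adapts classical arguments of Baker (see \cite{CG}) and of \cite{EL}. The use of returns to the critical point in section~\ref{sec:shrinking} is similar to the construction of Peters and Vivas \cite{PV}.

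\section{Non-existence of wandering domains}\label{sec:wandering}

This section contains the proof of theorem~\ref{thm:main}, preceded by four lemmas. The first two are deterministic.

We write $\dist$ for distance on the unit sphere and $dA$ for spherical area, of total mass $4\pi$. Hyperbolic metrics have curvature $-1$. Let $B=\{0,1,\infty\}\cap X$. For a finite set $A$ with $B\subset A\subset X$, let $\rho_A$ be the hyperbolic density of $X\setminus A$, and let $|W|_A$ be the area of $W\setminus A$ in this metric. By the Gauss--Bonnet formula,
\begin{equation}\label{eq:GB}
|X|_A\le2\pi\,\#A .
\end{equation}

Let $S_n$ be the set of singular values of $f_n$. For $k\ge0$ and $N\ge1$, let $A_{k,N}$ be the set of points of
$$\bigcup_{j=k}^{k+N}F_{k,j}^{-1}(B)$$
that are equal to $\infty$ or have modulus at most $N$. These sets are finite, contain $B$, and increase with $N$.

\begin{lemma}\label{lem:count}
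Let $\mathcal K\subset\{0,\ldots,n-N\}$. For each $k\in\mathcal K$, let $W^k\subset X$ be an open set on which $F_{k,n}$ is injective, and suppose that the sets $F_{k,n}(W^k)$ are pairwise disjoint. Then
$$\sum_{k\in\mathcal K}|W^k|_{A_{k,N}}\le2\pi\Big(3(n+1)+\sum_{j=1}^n\#S_j\Big).$$
\end{lemma}

\begin{proof}
Put
$$Q=\bigcup_{j=0}^nF_{j,n}(B)\ \cup\ \bigcup_{j=1}^nF_{j,n}(S_j),\qquad Y_j=X\setminus F_{j,n}^{-1}(Q).$$
Each $Y_j$ is the complement of a closed countable set containing $B$, so it is a hyperbolic domain. For $j\ge1$ it misses $S_j$, and $f_j^{-1}(Y_j)=Y_{j-1}$. Hence $f_j:Y_{j-1}\to Y_j$ is a covering, and $F_{k,n}:Y_k\to X\setminus Q$ is a local isometry of the hyperbolic metrics.

If $F_{k,j}(z)\in B$ for some $k\le j\le n$, then $F_{k,n}(z)\in Q$. So for $k\le n-N$ we have $Y_k\subset X\setminus A_{k,N}$, and by the Schwarz lemma the density of $Y_k$ is at least $\rho_{A_{k,N}}$. Injectivity now gives
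$$|W^k|_{A_{k,N}}\le|F_{k,n}(W^k)|_Q .$$
Sum over $k$, using disjointness and (\ref{eq:GB}).
\end{proof}

\begin{lemma}\label{lem:infinite}
If a component $W$ of $\FF_k$ is conformally equivalent to $\Delta$, then $|W|_{A_{k,N}}$ increases to $\infty$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $A=\bigcup_NA_{k,N}$, a countable set. Outside the closure of $A$ all the maps $F_{k,j}$ omit $B$, so by Montel's theorem this closure contains $X\setminus\FF_k$.

Fix $z\in W\setminus A$ and let $\pi_N:\Delta\to X\setminus A_{k,N}$ be a universal covering with $\pi_N(0)=z$. The maps $\pi_N$ omit $B$ and so form a normal family. By Hurwitz's theorem, a nonconstant limit takes values in $X\setminus A$. Its image is open, so it also misses the closure of $A$. Therefore every limit, constant or not, maps $\Delta$ into $W$.

By the Schwarz lemma, the increasing limit of $\rho_{A_{k,N}}(z)$ is at least the hyperbolic density of $W$ at $z$. Since $W$ has infinite hyperbolic area, monotone convergence finishes the proof.
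\end{proof}

We now bring in stationarity. All the random objects below are measurable, for the following reasons. By Marty's criterion, $\FF_k$ is the union of those disks of a countable base on which the spherical derivatives of the $F_{k,n}$ are uniformly bounded. Two points lie in the same component exactly when a finite chain of such disks joins them. The points of $A_{k,N}$ can be enumerated measurably, and $\rho_A$ depends continuously on a finite set $A$ of given cardinality.

For a random component $U$, we write $U^k_n$ for the component of $\FF_n$ containing $F_{k,n}(U^k)$, with $U^k_n=\emptyset$ if $U^k=\emptyset$. We abbreviate $U^0_n$ to $U_n$. Thus $U^k_n(\omega)=U_{n-k}(\sigma^k\omega)$. If $U$ is wandering, then almost surely the sets $U^0_n,\ldots,U^n_n$ are pairwise disjoint for each $n$.

\begin{lemma}\label{lem:transport}
Let $U$ be a wandering random component. Let $\mu_\omega$ be a random measure on $\Chat$ with $\EE\,\mu_\omega(\Chat)<\infty$, and let $i\in\{0,1\}$. Then almost surely
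$$\sum_{m\ge0}\mu_{\sigma^m\omega}(U_{m+i})<\infty .$$
\end{lemma}

\begin{proof}
By disjointness,
$$\sum_{k=0}^n\mu_{\sigma^n\omega}(U^k_{n+i})\le\mu_{\sigma^n\omega}(\Chat).$$
Since $\sigma$ preserves $\PP$, the $k$-th term has the same expectation as $\mu_{\sigma^m\omega}(U_{m+i})$ with $m=n-k$. So the partial sums of the series in the lemma have expectation at most $\EE\,\mu_\omega(\Chat)$.
\end{proof}

For $\ell\ge0$, let $E_\ell$ be the event that $U\ne\emptyset$ and $U_n\cap S_n=\emptyset$ for all $n>\ell$. These events increase with $\ell$.

\begin{lemma}\label{lem:disk}
Let $U$ be a wandering random component. Then $\PP(E_\ell)>0$ for some $\ell$. For every $\ell$, almost surely on $E_\ell$, the domain $U_\ell$ is conformally equivalent to $\Delta$ and all the maps $F_{\ell,n}$ are injective on it.
\end{lemma}

\begin{proof}
We apply lemma~\ref{lem:transport} three times. First, take $\mu_\omega$ to be counting measure on $S_\omega$ and $i=1$. This shows that almost surely $U_n$ meets $S_n$ for only finitely many $n$, which proves the first assertion. Second, take spherical area and $i=0$. This gives
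\begin{equation}\label{eq:small}
\area U_n\to0 .
\end{equation}
Third, define
$$d\nu_\omega(z)=\sum_{p\in f_\omega^{-1}\{0,\infty\}}\frac{dA(z)}{(\dist(z,p)+1/L_\omega)^2}\qquad\text{in case (R)},$$
$$d\nu_\omega(z)=\frac{dA(z)}{(\dist(z,\infty)+1/R_\omega)^2}\qquad\text{in case (E)}.$$
The total mass is at most an absolute constant times $(\deg f_\omega)(1+\log L_\omega)$ in the first case, and times $1+\log R_\omega$ in the second. So it is integrable, and almost surely
\begin{equation}\label{eq:nu}
\nu_{\sigma^n\omega}(U_n)\to0\ \text{ in case (R)},\qquad \nu_{\sigma^{n-1}\omega}(U_n)\to0\ \text{ in case (E)}.
\end{equation}

Fix $\omega\in E_\ell$ for which (\ref{eq:small}) and (\ref{eq:nu}) hold. For $n>\ell$, the domain $U_{n-1}$ is a component of $f_n^{-1}(U_n)$, and $U_n$ contains no singular value of $f_n$. So $f_n:U_{n-1}\to U_n$ is a covering. It suffices to prove that $U_\ell$ is simply connected. Indeed, the same then holds for all later $U_n$, because $E_\ell\subset E_n$. The coverings are therefore conformal isomorphisms, and by (\ref{eq:small}) the domains are hyperbolic.

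Let $\gamma$ be a nonconstant closed curve in $U_\ell$ and let $z_0\in\gamma$. Put $\gamma_n=F_{\ell,n}(\gamma)$ and $\delta_n=\diam\gamma_n$. Let $D_n$ be the closed spherical disk with center $F_{\ell,n}(z_0)$ and radius $\delta_n$, so that $\gamma_n\subset D_n$. By (\ref{eq:small}) and Hurwitz's theorem, every limit of the maps $F_{\ell,n}$ on $U_\ell$ is constant. Hence $\delta_n\to0$. We claim that there is $c>0$ such that
\begin{equation}\label{eq:fat}
\area(U_n\cap D_n)\ge c\,\delta_n^2\qquad\text{for all large }n.
\end{equation}

Suppose not, and pass to a subsequence along which $\area(U_n\cap D_n)/\delta_n^2\to0$. Let $r_n$ be a rotation of the sphere taking $F_{\ell,n}(z_0)$ to $0$, and let $g_n=(r_n\circ F_{\ell,n})/\delta_n$ on $U_\ell$. Then $g_n(z_0)=0$, the Euclidean diameter of $g_n(\gamma)$ tends to $1/2$, and the area of $g_n(U_\ell)\cap\{|w|<1/3\}$ tends to zero. The last fact shows that $g_n$ omits three values converging to distinct limits. So a further subsequence converges to a meromorphic function, which vanishes at $z_0$ and is nonconstant on $\gamma$. By Hurwitz's theorem the sets $g_n(U_\ell)$ eventually contain a fixed disk about $0$. This contradiction proves (\ref{eq:fat}).

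From now on $n$ is so large that (\ref{eq:fat}) holds and all later $\delta_n$ are less than $1/10$.

\smallskip
\emph{Case} (R). Let $H_n$ be the complement of that component of $\Chat\setminus\gamma_n$ which contains $\Chat\setminus D_n$. It is a continuum with connected complement, and $\partial H_n\subset\gamma_n\subset H_n\subset D_n$. Since $f_{n+1}$ is open, the boundary of $f_{n+1}(H_n)$ lies in $\gamma_{n+1}$. So either
$$f_{n+1}(H_n)\subset H_{n+1}\qquad\text{or}\qquad f_{n+1}(H_n)\supset\Chat\setminus D_{n+1}.$$
Suppose the second alternative holds. Then $f_{n+1}(H_n)$ contains $0$ or $\infty$, so $D_n$ contains a point $p\in f_{n+1}^{-1}\{0,\infty\}$. Also $f_{n+1}(H_n)$ has diameter $\pi$, so $2\delta_nL_{\sigma^n\omega}\ge\pi$. Hence $\dist(z,p)+1/L_{\sigma^n\omega}\le3\delta_n$ on $D_n$, and (\ref{eq:fat}) gives $\nu_{\sigma^n\omega}(U_n)\ge c/9$. By (\ref{eq:nu}), this happens for only finitely many $n$.

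Thus there is $m$ with $F_{m,n}(H_m)\subset H_n$ for all $n\ge m$. As $\diam H_n\to0$, the interior of $H_m$ lies in $\FF_m$. So does its boundary, and therefore $H_m\subset U_m$. A continuum with connected complement has arbitrarily small simply connected neighborhoods, so $\gamma_m$ is null-homotopic in $U_m$. Since $F_{\ell,m}:U_\ell\to U_m$ is a covering, $\gamma$ is null-homotopic in $U_\ell$.

\smallskip
\emph{Case} (E). Take $\gamma$ to be a Jordan curve with inside $G$, and put $G_n=F_{\ell,n}(G)$. This is a bounded open set with boundary in $\gamma_n$. So either $G_n\subset D_n$ or $G_n\supset\Chat\setminus D_n$. Suppose the second alternative holds, with $n>\ell$. Then $\infty\in D_n$, and hence $0\in G_n$.

Let $R=R_{\sigma^{n-1}\omega}$. The set $\{|w|>R\}$ contains no singular value of the transcendental map $f_n$, so the components of its preimage are simply connected \cite{EL}. If $\gamma_n$ lay in $\{|w|>R\}$, then $\gamma_{n-1}$ would lie in one of these components. So would $G_{n-1}$, and this contradicts $0\in G_n$. Thus $D_n$ contains both $\infty$ and a point of modulus at most $R$, which gives $2\delta_n\ge1/R$. Hence $\dist(z,\infty)+1/R\le4\delta_n$ on $D_n$, and (\ref{eq:fat}) gives $\nu_{\sigma^{n-1}\omega}(U_n)\ge c/16$. By (\ref{eq:nu}), this happens for only finitely many $n$.

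So $G_n\subset D_n$ for all large $n$. The maps $F_{\ell,n}$ are therefore normal on $G$, and $G\subset U_\ell$. Thus $U_\ell$ is simply connected in this case too.
\end{proof}

\vspace{.1in}
\noindent{\bf Theorem~\ref{thm:main}.} \ {\em Under either {\rm(R)} or {\rm(E)}, no random component is wandering.}

\begin{proof}
Suppose that $U$ is wandering, and choose $\ell$ with $\PP(E_\ell)>0$. Define
$$Z_N(\omega)=|U_\ell|_{A_{\ell,N}}\ \text{ on }E_\ell,\qquad Z_N(\omega)=0\ \text{ elsewhere}.$$
By lemmas~\ref{lem:disk} and~\ref{lem:infinite}, $Z_N$ increases to $\infty$ almost surely on $E_\ell$. Hence $\EE Z_N\to\infty$.

Fix $N$ and let $n\ge N+\ell$. For each $0\le k\le n-N-\ell$ with $\sigma^k\omega\in E_\ell$, put $W^{k+\ell}=U^k_{k+\ell}$. Then
$$|W^{k+\ell}|_{A_{k+\ell,N}}=Z_N(\sigma^k\omega).$$
Almost surely, $F_{k+\ell,n}$ is injective on $W^{k+\ell}$, by lemma~\ref{lem:disk} applied at $\sigma^k\omega$. The images lie in the sets $U^k_n$, which are pairwise disjoint. So lemma~\ref{lem:count} gives
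$$\sum_{k=0}^{n-N-\ell}Z_N(\sigma^k\omega)\le2\pi\Big(3(n+1)+\sum_{j=1}^n\#S_j\Big).$$
Take expectations, divide by $n$ and let $n\to\infty$. We obtain
$$\EE Z_N\le2\pi\big(3+\EE\,\#S_\omega\big).$$
The right side is finite and does not depend on $N$, which is a contradiction.
\end{proof}

\section{Merging of components is almost sure}\label{sec:merging}

To pass to individual sequences, we observe that the last large member of a class of merging components would define a wandering random component.

\vspace{.1in}
\noindent{\bf Theorem~\ref{thm:path}.} \ {\em Under either {\rm(R)} or {\rm(E)}, the following statements hold almost surely.
\begin{enumerate}
\item For every component $V$ of $\FF_0$ and every $0<\epsilon<\area V$, there are infinitely many $k$ such that $V$ merges with an $\epsilon$-large component of $\FF_k$.
\item For every $\epsilon>0$ we have $N_n(\epsilon)/n\to0$.
\end{enumerate}}

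\begin{proof}
It is enough to treat each rational $\epsilon>0$ separately. Fix a point $q\in\C$ with rational coordinates. Let $U(\omega)$ be the component of $\FF_0$ containing $q$, provided that it exists, is $\epsilon$-large, and merges with no $\epsilon$-large component of any $\FF_k$ with $k\ge1$. Otherwise let $U(\omega)=\emptyset$. By construction, nonempty sets $U^j$ and $U^k$ with $j<k$ never merge. Theorem~\ref{thm:main} therefore implies that $U=\emptyset$ almost surely.

Now let $q$ vary and use stationarity. Almost surely, every $\epsilon$-large component at any time merges with an $\epsilon$-large component at a later time. Since merging is transitive, (1) follows.

Let $\tau(\omega)$ be the least $m\ge1$ with the following property: for each $\epsilon$-large component $V$ of $\FF_0$, there is an $\epsilon$-large component $V'$ of some $\FF_k$, $1\le k\le m$, with $V_m=V'_m$. There are at most $4\pi/\epsilon$ such components $V$, so $\tau<\infty$ almost surely.

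Each component counted by $N_n(\epsilon)$ comes from an $\epsilon$-large component at a latest time $k\le n$, and for this $k$ we have $\tau(\sigma^k\omega)>n-k$. Hence, for every positive integer $M$,
$$N_n(\epsilon)\le\frac{4\pi}{\epsilon}\Big(M+\#\{0\le k\le n:\tau(\sigma^k\omega)>M\}\Big).$$
Let $\mathcal I$ be the algebra of invariant events. By Birkhoff's ergodic theorem,
$$\limsup_{n\to\infty}\frac{N_n(\epsilon)}{n}\le\frac{4\pi}{\epsilon}\,\PP(\tau>M\mid\mathcal I).$$
The right side tends to zero almost surely as $M\to\infty$, and this proves (2).
\end{proof}

\section{Skew products over a Siegel disk}\label{sec:siegel}

Let $P$ be as in theorem~\ref{thm:siegel}, and write $P^n(z,w)=(\lambda^nz,p^n_z(w))$. The Fatou set of $P$ is the set where the functions $p_z^n(w)$ of two variables form a normal family of maps to $\Chat$. Let $K$ be the set of points at which $p_z^n(w)$ is bounded in $n$. For a set $H\subset\Delta\times\C$, write $H_z$ for its slice over $z$.

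For each $r<1$ there is an \emph{escape radius} $R_0$, such that $|p_z(w)|\ge2|w|$ whenever $|z|\le r$ and $|w|\ge R_0$. It follows in the usual way that $K$ is closed and that the Fatou set of $P$ is the complement of $\partial K$. By the maximum principle each $\C\setminus K_z$ is connected, so the complement of $K$ is a single invariant Fatou component. Likewise, the bounded Fatou components of the sequence $p_z,p_{\lambda z},p_{\lambda^2z},\ldots$ are the components of $\inter(K_z)$.

Theorem~\ref{thm:main} concerns $\inter(K_z)$, which can be larger than the slice $(\inter K)_z$. The next lemma overcomes this difficulty. Its proof is a variant of the classical Hartogs radius argument, and it uses two standard facts from \cite{Ra}.
\begin{itemize}
\item (Vesentini.) The logarithm of the spectral radius of a holomorphic matrix valued function is subharmonic.
\item (Brelot--Cartan.) If a supremum $u$ of subharmonic functions is locally bounded above, then $u$ equals its upper semicontinuous regularization outside a polar set, and hence outside a set of area zero.
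\end{itemize}

\begin{lemma}\label{lem:slice}
For almost every $z\in\Delta$, each component of $\inter(K_z)$ that meets $(\inter K)_z$ is contained in $(\inter K)_z$.
\end{lemma}

\begin{proof}
Call a pair $(D,a)$ \emph{admissible} if $D$ is a relatively compact disk in $\Delta$ with rational center and radius, $a\in\mathbb Q+i\mathbb Q$, and $D\times\{|w-a|<\delta\}\subset K$ for some $\delta>0$. For such a pair and for $z\in D$, let $R(z)\ge\delta$ be the Euclidean distance from $a$ to $\C\setminus K_z$.

Let $R_0$ be an escape radius for a disk $\{|z|\le r\}$ containing $D$. For $n\ge0$ and $c\in\mathbb Q+i\mathbb Q$ with $|c|>R_0$, put
$$u_{n,c}(z)=\max\{-\log|w-a|:\ p_z^n(w)=c\}.$$
The numbers $t=1/(w-a)$ occurring here are the roots of the polynomial
$$t^{d^n}\big(p^n_z(a+1/t)-c\big).$$
Its coefficients are holomorphic in $z$, and its leading coefficient $p_z^n(a)-c$ does not vanish on $D$. Applying Vesentini's theorem to the companion matrix, we see that $u_{n,c}$ is subharmonic on $D$.

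Since the maps $p^n_z$ are open, the solutions of all the equations $p_z^n(w)=c$ form a dense subset of $\C\setminus K_z$. Therefore
$$\sup_{n,c}u_{n,c}(z)=-\log R(z)\le-\log\delta .$$
By the Brelot--Cartan theorem, $R$ is lower semicontinuous at almost every point of $D$. At such a point $z$,
\begin{equation}\label{eq:hartogs}
\{w:|w-a|<R(z)\}\subset(\inter K)_z .
\end{equation}
There are countably many admissible pairs. So for almost every $z\in\Delta$, (\ref{eq:hartogs}) holds for all admissible pairs with $z\in D$.

Fix such a $z$ and a component $V$ of $\inter(K_z)$. The set $V'=V\cap(\inter K)_z$ is open, and we show that it is closed in $V$. Let $w\in V$ lie in the closure of $V'$, and choose $\eta>0$ so that the disk of radius $3\eta$ about $w$ lies in $V$. Choose a rational point $a\in V'$ with $|a-w|<\eta$. Then $(D,a)$ is admissible for some disk $D$ containing $z$, and $R(z)\ge2\eta$. By (\ref{eq:hartogs}), $w\in V'$. Thus $V'$ is either empty or all of $V$.
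\end{proof}

\vspace{.1in}
\noindent{\bf Theorem~\ref{thm:siegel}.} \ {\em Every Fatou component of $P(z,w)=(\lambda z,p_z(w))$ is eventually periodic.}

\begin{proof}
Suppose that $\Omega$ is a component of $\inter K$ whose images $P^n(\Omega)$ are pairwise disjoint. Choose a disk $D\subset\{|z|<r\}$, with $r<1$, and a point $a$ such that $D\times\{a\}\subset\Omega$.

Let $\Theta=\{|z|<r\}$ with normalized area, let $\sigma(z)=\lambda z$, and let $f_z=p_z$. These polynomials lie in a compact family of rational maps of degree $d$, so (R) holds. For $z\in D$ let $U(z)$ be the component of $\inter(K_z)$ containing $a$, and for $z\notin D$ let $U(z)=\emptyset$. This is a random component.

By lemma~\ref{lem:slice}, $U(z)\subset\Omega_z$ for almost every $z$. Since rotations preserve null sets, for almost every $z$ we have $U(\lambda^kz)\subset\Omega_{\lambda^kz}$ for all $k\ge0$. A rational map sends each Fatou component onto a Fatou component at the next time. Hence
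$$\{\lambda^nz\}\times U^k_n\subset P^{n-k}(\Omega),\qquad 0\le k\le n .$$
The sets on the right are pairwise disjoint, so $U$ is wandering. This contradicts theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:siegel}]
A Fatou component with bounded orbit is a component $\Omega$ of the interior of the set of points with bounded orbit. Its projection lies in a bounded Fatou component of $p$. By Sullivan's Theorem and the classification of periodic components, the projection is eventually mapped into an attracting basin, a parabolic basin, or a Siegel disk of some period $s$. In the last case, in the linearizing coordinate, $P^s$ has the form in theorem~\ref{thm:siegel} over this disk. So two distinct iterates of $\Omega$ lie in the same component, and $\Omega$ does not wander.
\end{proof}

\section{Non-recurrence of components}\label{sec:shrinking}

In the following construction the critical orbit returns to the critical point after longer and longer excursions. The times of return are chosen so that the whole sequence is stationary.

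\vspace{.1in}
\noindent{\bf Theorem~\ref{thm:shrink}.} \ {\em There is a stationary ergodic sequence of polynomials $f_n(z)=z^4-a_n$, with $1.2\le a_n\le2^{1/3}$, such that almost surely $0$ lies in a component $U$ of $\FF_0$ with $\diam U_n\to0$.}

\begin{proof}
Let $\Theta=\Z_2\setminus\Z$, where $\Z_2$ is the group of $2$-adic integers with Haar measure. The map $\sigma\omega=\omega+1$ is ergodic. Let $v=v(\omega)$ be the $2$-adic valuation, and let $T=T(\omega)$ be the least integer $T\ge3$ with $v(\omega+T)=v(\omega)+1$. The last condition fixes the residue of $T$ modulo $2^{v+2}$ to be $2^v$ or $3\cdot2^v$, so
$$2^v\le T\le5\cdot2^v .$$
Put $\beta=2^{1/3}$, so that $\beta^4=2\beta$. In this proof diameters are Euclidean.

\smallskip
\emph{The maps.} For a measurable function $a:\Theta\to[1.2,\beta]$, let
$$g_j(y)=(y+a(\omega+j))^{1/4},$$
with the principal branch, and define
$$(\Phi a)(\omega)=g_1\circ g_2\circ\cdots\circ g_{T-1}(0).$$
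We have $g_{T-1}(0)\in[1,\beta]$, and each $g_j$ maps $[1,\beta]$ into $[1.2,\beta]$. Since $T\ge3$, the function $\Phi a$ again takes values in $[1.2,\beta]$. The derivative of $x^{1/4}$ is at most $1/4$ for $x\ge1$. So $\Phi$ is Lipschitz in the supremum norm with constant $\frac14+\frac1{16}+\cdots=\frac13$, and it has a fixed point $a$.

Let $f_\omega(z)=z^4-a(\omega)$, so that $g_j$ is an inverse branch of $f_{j+1}$. The critical orbit $z_j=F_{0,j}(0)$ is
$$z_1=-g_1(z_2),\qquad z_j=g_j\circ\cdots\circ g_{T-1}(0)\quad(2\le j<T),\qquad z_T=0 .$$

\smallskip
\emph{The component.} We have $|z_j|\le\beta$, and $|f_\omega'|<32$ on $\{|z|\le\beta+1/2\}$. Put $r(\omega)=32^{-3\cdot2^{v}}$. If $|z|\le r(\omega)$, then by induction $|F_{0,j}(z)-z_j|\le32^{j-1}r(\omega)^4<1/2$ for $1\le j\le T$. In particular
$$|F_{0,T}(z)|\le32^{(5-12)2^v}\le r(\omega+T).$$
Repeating this, we see that the disk $\{|z|\le r(\omega)\}$ has bounded orbit. So $0$ lies in a component $U(\omega)$ of $\FF_0$ with bounded orbit, and $U_T=U(\omega+T)$. Points with $|z|>\beta$ escape, so $U(\omega)\subset\{|z|\le\beta\}$.

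By the maximum principle $U(\omega)$ is simply connected. It is symmetric in the real axis, so it meets that axis in an interval. Every branch $y\mapsto-(y+a)^{1/4}$ with $a\in[1.2,\beta]$ maps $I=[-0.85,-0.75]$ into itself. Hence some point of $I$ has its whole orbit in $I$. Since $|f_\omega'|>1.6$ on $I$, this point is not in $\FF_0$. It follows that, for every $\omega$,
\begin{equation}\label{eq:slit}
U(\omega)\cap(-\infty,-0.85]=\emptyset .
\end{equation}

\smallskip
\emph{The diameters.} By (\ref{eq:slit}) at $\omega+T$, the branch $g_{T-1}$ is univalent on $U_T$. Thus $U_{T-1}=g_{T-1}(U_T)$, and this set lies in the right half-plane. Each $g_j$ maps that half-plane into itself, with $|g_j'|\le1/4$ there. Hence $U_j=g_j(U_{j+1})$ for $2\le j<T$ and $U_1=-g_1(U_2)$, so that
\begin{equation}\label{eq:pull}
\diam U_j\le4^{-(T-1-j)}\diam U_{T-1},\qquad1\le j<T .
\end{equation}
For $z\in U(\omega)$ this gives
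$$|z|^4=|f_1(z)-f_1(0)|\le\diam U_1\le3\cdot4^{2-T}.$$
Therefore $\diam U(\omega)\to0$ uniformly as $v(\omega)\to\infty$.

When $v(\omega)$ is large we thus have $U_T\subset\{|z|<0.2\}$. On that disk $|g_{T-1}'|\le1/4$, so (\ref{eq:pull}) gives $\diam U_j\le\diam U_T$ for $1\le j\le T$. Finally, the valuation increases by one at each of the successive return times. So $\diam U_n\to0$.
\end{proof}

We do not know whether such shrinking can occur for independent identically distributed maps. Theorems~\ref{thm:main}, \ref{thm:path} and~\ref{thm:shrink} combine to give the following description of the stationary case.

\begin{cor}
For a stationary sequence satisfying {\rm(R)} or {\rm(E)}:
\begin{enumerate}
\item no random component is wandering;
\item almost surely, every Fatou component merges, at arbitrarily late times, with components whose areas are bounded below;
\item the forward orbit of a component may nevertheless shrink to diameter zero, even for a bounded ergodic sequence of polynomials.
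\end{enumerate}
\end{cor}

\end{document}
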